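\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\ee}{\mathbf e}
\newcommand{\red}{{\rm red}}
\newcommand{\adiv}{{\rm adiv}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{fil}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sw}{Sw}
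\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cx}{cx}

\begin{document}
\title{Ramified class field theory from rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove a uniform finite presentation theorem for the abelian fundamental
group with modulus of a normal projective variety over a large finite field.
The generators are the rational points, and the relations are divisors of
functions of bounded degree on smooth curves of bounded degree. All bounds are
independent of the field and of its characteristic. Dually, a function on the
rational points which is a ray class character on each of these curves comes
from a character of the fundamental group. As an application, we show that
rational equivalence of 0-cycles on a smooth projective variety over
$\ov{\F}_p$, with or without modulus, is generated by one bounded family.
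\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
This paper shows that the ramified class field theory of a variety over a large
finite field is determined by its rational points and one bounded family of
curves. We begin with the background and the precise statements.

\subsection{The presentation theorem}
Let $k$ be a finite field of characteristic $p$ with $q$ elements. A
\emph{pair} $(X,D)$ over $k$ will consist of a normal, geometrically integral,
closed subvariety $X\subset\PP^r_k$ of dimension $d\ge2$ and an effective Cartier
divisor $D\subset X$, possibly empty, such that $U=X\setminus D$ is smooth.
Let $\Fil_DH^1(U)$ be the group of characters in $H^1(U,\Q/\Z)$ whose Artin
conductors at the generic points of $D$, in the sense of Matsuda \cite{Matsuda},
are at most the multiplicities of $D$. Its Pontryagin dual
$\pi_1^{\adiv}(X,D)$ classifies the abelian covers of $U$ with ramification
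bounded by $D$ (see \cite{GK-idele}, \cite{GK-duality}).

Class field theory seeks generators and relations for this group. Kato and
Saito found them in the unramified case \cite{KS-83}, and they introduced the
idele class group $H^d_{\rm nis}(X,\sK^M_{d,(X,D)})$ for the ramified case
\cite{KS-86}. Gupta and Krishna \cite{GK-idele} proved that its degree zero
part is $\pi_1^{\adiv}(X,D)_0$. If $X$ is smooth, the same is true for the Chow
group with modulus $\CH_0(X|D)$, by the work of Kerz--Saito \cite{Kerz-Saito},
Binda--Krishna--Saito \cite{BKS} and Gupta--Krishna \cite{GK-idele}. A
logarithmic version is given in \cite{GK-duality}.

Each of these theorems describes a finite group by an infinite presentation,
which involves points and subvarieties of all degrees. One expects from the
Chebotarev theorem that few generators are needed. The difficulty lies in the
relations. Finitely many of them suffice for a given pair, but the theorems
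above do not say which ones. Nor do they bound the degrees of the required
curves as $k$ grows, even when $D$ is empty. Our main result does both.

We say that $(X,D)$ has \emph{complexity at most $c$} if $r\le c$ and the
schemes $X$ and $D$ are defined in $\PP^r$ by forms of degree at most $c$. For a
tuple $z=(z_1,\dots,z_{d-1})$ of forms of positive degrees, put
$C_z=X\cap\{z=0\}$. We call $z$ and $C_z$ \emph{good} if $C_z$ is a smooth curve
and $C_z\cap D_\red$ is finite and \'etale over $k$. The \emph{level} is the
largest of the degrees of the $z_i$. Let $R_N\subset\Z[U(k)]$ be the subgroup
generated by the divisors $\dv(f)$, where
\begin{itemize}
\item $f\in k(C)^\times$ for a good curve $C$ of level at most $N$;
\item $f\equiv1$ modulo $C\cap D$;
\item all zeros and poles of $f$ are rational points.
\end{itemize}

\begin{thm}\label{thm:main-1}
For every $c$, there are integers $N$, $B$ and $q_0$ with the following property.
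Let $(X,D)$ be a pair of complexity at most $c$ over a finite field $k$ with at
least $q_0$ elements. Then the Frobenius elements define an injective homomorphism
\[
\Z[U(k)]/R_N\to\pi_1^{\adiv}(X,D)
\]
which is an isomorphism on the degree zero parts. Moreover, $R_N$ is generated
by those divisors $\dv(f)$ as above for which $\deg(f)\le B$.
\end{thm}

The characteristic and the divisor $D$ are arbitrary. Some lower bound on $q$ is
necessary because $U(k)$ can be empty. For each $c$, the bound excludes only
finitely many pairs. We have not computed $N$, $B$ or $q_0$. Together with the
theorems recalled above, Theorem~\ref{thm:main-1} gives the following.

\begin{cor}\label{cor:main-2}
Under the assumptions of Theorem~\ref{thm:main-1}, the cycle class map induces
an isomorphism
\[
\Z[U(k)]/R_N\xrightarrow{\cong}H^d_{\rm nis}(X,\sK^M_{d,(X,D)}).
\]
If $X$ is smooth, then also $\Z[U(k)]/R_N\cong\CH_0(X|D)$.
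\end{cor}

\subsection{The existence theorem}
Wiesend \cite{Wiesend} initiated the construction of covers of $U$ from
compatible covers of the curves in $U$ (see also \cite{Kerz-Schmidt} and
\cite{Drinfeld}). Deligne asked whether every compatible system of lisse sheaves
on curves with bounded ramification comes from $U$ (see \cite{Esnault-Kerz}). The
theorem of Kerz and Saito answers this in rank one. These results take as input
data on all closed points and all curves. The dual form of
Theorem~\ref{thm:main-1} needs only a function on the finite set $U(k)$.

For a character $\chi$ and a closed point $x$, we write $\chi(x)$ for the value
of $\chi$ on the Frobenius element at $x$.

\begin{thm}\label{thm:main-3}
Under the assumptions of Theorem~\ref{thm:main-1}, the following are equivalent
for a function $\varphi\colon U(k)\to\Q/\Z$.
\begin{enumerate}
\item There is $\chi\in\Fil_DH^1(U)$ with $\varphi(x)=\chi(x)$ for all $x\in U(k)$.
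\item For every good curve $C$ of level at most $N$, there is a character
$\chi_C$ of $\pi_1(C\setminus D)$, of conductor at most $C\cap D$, with
$\varphi(x)=\chi_C(x)$ for all $x\in(C\setminus D)(k)$.
\end{enumerate}
The character $\chi$ is unique.
\end{thm}

The order of $\varphi$ is not restricted. When $U$ is an affine space over
$\F_p$ and $\varphi$ has order $p$, the statement resembles the
characterization of polynomials of low degree by their restrictions to lines
(see \cite{RS}).

\subsection{Rational equivalence over $\ov{\F}_p$}
Since the bounds do not depend on $k$, they persist over its algebraic closure.

\begin{cor}\label{cor:main-4}
Let $(X,D)$ be a pair of complexity at most $c$ over $\ov{\F}_p$ with $X$ smooth.
Then every 0-cycle on $U$ which vanishes in $\CH_0(X|D)$ is a sum of divisors of
functions $f\equiv1$ modulo $D$, of degree at most $B$, on good curves of level at
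most $N$.
\end{cor}

\subsection{Overview of proofs}
The main task is to prove (2) $\Rightarrow$ (1) in Theorem~\ref{thm:main-3}.
We use class field theory only for curves. After some preparation in
\S\ref{sec:prelim}, the argument has three steps.

In \S\ref{sec:closed}, we compare the characters on two curves by means of a
third curve which meets both in rational points only. This shows that the
ramification of $\chi_C$ depends only on the equations of $C$ modulo $D$, and that
$\varphi$ extends canonically to closed points of bounded degree. The first
assertion is modelled on the relations which Kerz and Saito obtain from $K_2$ in
\cite[\S1]{Kerz-Saito}.

In \S\ref{sec:norm}, we take norms to get a function $\psi$ on $U(K)$, where
$K/k$ has bounded degree. A linkage argument shows that $\psi$ is essentially a
character on most curves over $K$ of a fixed small level.

In \S\ref{sec:character}, we construct a global character from $\psi$. We sum
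the squares of the correlations of $\psi$ with characters on curves. This sum
counts points on a variety built from generalized Jacobians, and its leading term
involves only characters of $\pi_1(U)$. Sawin's quantitative sheaf theory
\cite{SFFK} controls the error when $|K|$ exceeds a fixed power of the order of
$\psi$. This is why we need $K$: the order can be as large as a fixed power of
$q$. We descend the character to $k$ and finish the proofs in \S\ref{sec:proofs}.

\subsection{Notation}
For a closed subscheme $Y\subset\PP^r$, we let $I_Y(e)$ be the space of forms of
degree $e$ vanishing on $Y$. For a curve $C\subset X$, we put
$C^\circ=C\setminus D$, and $v\cdot C$ denotes the 0-cycle cut out on $C$ by a
form $v$. Functions on points are extended linearly to 0-cycles. A character is
\emph{constant} if it comes from the base field. We write $\ee(t)=\exp(2\pi it)$.
We fix $\ell\in\{2,3\}$ different from $p$ and an isomorphism
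$\Ql\cong\mathbb C$. The rank one sheaf with trace function $\ee(\chi(x))$ is
denoted by $\sL_\chi$.

\section{Bounded families and curves}\label{sec:prelim}
We fix $c$ and put $N_0=c+3$. All pairs will have complexity at most $c$. This
section sets up our conventions on uniformity and collects the facts about good
curves which we need.

\subsection{Boundedness}\label{sec:bounded}
An integer is \emph{bounded} if it is at most a constant depending only on $c$
and on the bounds fixed earlier in the argument. A scheme, morphism or
constructible set is bounded if it is a fibre of a family of finite type over
$\Z$ which depends only on these data. The symbol $O(\cdot)$ and the phrase
`$q$ is large' have the same meaning. The geometric conditions which we impose on
forms are constructible in the coefficients of all the equations involved, so they
define bounded sets. We use the following standard facts.

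\begin{enumerate}
\item[(B1)] Let $Y,Y'\subset\PP^r$ be bounded and let $e$ exceed a suitable
bounded integer. Then $I_Y(e)$ generates the ideal sheaf of $Y$, every section of
$\sO_Y(e)$ lifts to a form, and $I_{Y\cap Y'}(e)=I_Y(e)+I_{Y'}(e)$. Also,
$I_Y(e)$ maps onto the sections on any geometric subscheme of length at most four
disjoint from $Y$. For $Y=D$, the last property holds for all $e\ge N_0$.
\item[(B2)] A dense bounded constructible subset of a bounded geometrically
irreducible $k$-variety of dimension $m$ has $q^m+O(q^{m-1/2})$ rational points
\cite{LW}. Thus a `general' choice can be made over $k$ when $q$ is large.
\item[(B3)] Consider an affine space of sections of a line bundle on a smooth
variety, whose space of directions maps onto the 1-jets at every point. A general
member has a smooth zero scheme of codimension one. This form of Bertini's theorem
is a dimension count, valid in every characteristic.
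\end{enumerate}

Goodness is an open condition on tuples. A good curve is geometrically connected
\cite[Th\'eor\`eme~7.1]{Jouanolou}, and $X$ and $D_\red$ are smooth along it.

We often write a tuple as $(z,s)$, where $z$ is one form and $s$ consists of the
other $d-2$. If $(z,s)$ is good, then the surface $S=X\cap\{s=0\}$ and the curve
$S\cap D_\red$ are smooth along the ample divisor $\{z=0\}$. Hence they are smooth
outside finite sets. By (B3), if $e$ is as in (B1) and $y$ is general in a coset
of $I_Y(e)$, then $(y,s)$ satisfies the conditions for goodness at all points
outside $Y$.

\subsection{Ray class groups of curves}
For a good curve $C$, let $\Pic(C,D)$ be the ray class group with modulus
$C\cap D$. Its characters with values in $\Q/\Z$ are the elements of
$H^1(C^\circ,\Q/\Z)$ of conductor at most $C\cap D$ \cite[Chapter~VI]{Serre}.
Such a character $\chi$ has a \emph{boundary character}
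\[
\lambda\colon\sO(C\cap D)^\times\to\Q/\Z,\qquad
\lambda(f|_{C\cap D})=\chi(\dv(f)).
\]
It vanishes exactly when $\chi$ is unramified on $C$.

\begin{lem}\label{lem:curve}
Let $C$ be a good curve of bounded level, and let $A\subset C^\circ(k)$ omit a
bounded number of points. There are bounded integers $\kappa$ and $b$ such that
the following hold when $q$ is large.
\begin{enumerate}
\item The group $\Pic^0(C,D)$ has at most $q^\kappa$ elements.
\item Every class of degree $b$ is a sum of $b$ points of $A$.
\item The map $\Z[A]\to\Pic(C,D)$ is surjective. Its kernel is generated by
divisors of functions $f\equiv1$ modulo $C\cap D$ with $\deg(f)\le b+1$.
\end{enumerate}
\end{lem}
\begin{proof}
This is a standard use of the Weil bounds. They give (1) with
$\kappa=2g(C)+\deg(C\cap D)$. They also give
$|\sum_{x\in A}\ee(\chi(x))|\le q^{-1/4}|A|$ for every non-constant character
$\chi$ of $\Pic(C,D)$. Fourier inversion now proves (2) with $b=4\kappa+1$.

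Fix $x_0\in A$ and choose a representative as in (2) for each class of degree
$b$. Every sum of $b+1$ points of $A$ is equivalent to $x_0$ plus a chosen
representative. These relations reduce any sum of $m>b$ points to $(m-b)x_0$ plus
a chosen representative. This proves (3).
\end{proof}

\begin{defn}
A function $\varphi\colon U(k)\to\Q/\Z$ is \emph{$N$-reciprocal} if it vanishes
on $R_N$.
\end{defn}

For bounded $N$ and large $q$, Lemma~\ref{lem:curve} shows that this is condition
(2) of Theorem~\ref{thm:main-3}. The characters $\chi_C$ are then unique, and they
take values in the subgroup generated by the values of $\varphi$. We write
$\lambda_C$ for their boundary characters.

\subsection{Conductors}
We recall Deligne's semicontinuity theorem \cite[2.1.1, 2.1.2]{Laumon}. Consider
a smooth relative curve, a divisor which is finite and \'etale over the base, and
a lisse sheaf on its complement. The sum of the Swan conductors on the geometric
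fibres is a constructible, lower semicontinuous function on the base. If it is
constant and the curve is proper, then the compactly supported direct images of
the sheaf are lisse.

Let $D_i$ be the irreducible components of $D_{\ov k}$ and $m_i$ their
multiplicities. For $\chi\in H^1(U,\Q/\Z)$, let $a_i$ be the larger of $1$ and
Matsuda's conductor along $D_i$. Thus $\chi\in\Fil_DH^1(U)$ if and only if
$a_i\le m_i$ for all $i$.

\begin{lem}\label{lem:conductor}
For every good curve $C$ over $\ov k$ and $P\in C\cap D_i$, one has
$\Sw_P(\chi|_C)\le a_i-1$. For a general tuple of given degrees, equality holds
for all $i$ and $P$.
\end{lem}
\begin{proof}
By \cite{Yatagawa}, $a_i$ is the total dimension of $\sL_\chi$ along $D_i$ in the
sense of Abbes and Saito. By \cite[Corollary~3.9]{Saito}, it equals
$1+\Sw_P(\chi|_C)$ if $C$ meets $D_i$ at a general point $P$ in a general
direction. This proves the second assertion. The first follows by applying
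semicontinuity, \'etale locally on the space of good tuples, to each boundary
section separately.
\end{proof}

In particular, (1) implies (2) in Theorem~\ref{thm:main-3}.

\subsection{Curves with a fixed boundary}\label{sec:class}
Let $z^0$ be a good tuple of forms of degree $N_0$. Its \emph{class} is the affine
space $z^0+I_D(N_0)^{d-1}$. All curves in the class meet $D$ in the same
subscheme. Let $T$ be the open subset of good tuples in the class, and let
$\sC^\circ\to T$ be the universal open curve. Let $\ov\eta$ be a geometric generic
point of $T$. We denote the function fields of $U^j_{\ov k}$ and
$(C_{\ov\eta})^j$ by $F_j$ and $\Omega_j$. By (B1), we have $F_j\subset\Omega_j$
for $j\le3$.

\begin{lem}\label{lem:closed}
For $j\le3$, the field $F_j$ is separably closed in $\Omega_j$. Equivalently, the
map of absolute Galois groups $\Gal(\Omega_j)\to\Gal(F_j)$ is surjective.
\end{lem}
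\begin{proof}
We use induction, starting from $F_0=\ov k$. Let $x_1,\dots,x_j$ be the
tautological points. The tuples in the class which vanish at $x_1,\dots,x_{j-1}$
form a product of affine spaces over $\ov F_{j-1}$, and $\ov\eta$ lies over its
generic point. By (B1), the directions of each factor separate the other points
of $U$. We apply Bertini's irreducibility theorem
\cite[Th\'eor\`eme~6.3]{Jouanolou} $d-1$ times to an arbitrary connected finite
\'etale cover of an open subset of $U_{\ov F_{j-1}}$. It shows that
$\ov F_{j-1}(x_j)$ is separably closed in $\ov\Omega_{j-1}(x_j)$.

A finite separable extension of $F_j$ inside $\Omega_j$ is therefore of the form
$F'(x_j)$, with $F'$ finite and separable over $F_{j-1}$. As $\Omega_{j-1}$ is
algebraically closed in $\Omega_j$, we have $F'\subset\Omega_{j-1}$. Hence
$F'=F_{j-1}$ by induction.
\end{proof}

\section{Extension to closed points}\label{sec:closed}
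Let $(X,D)$ be a pair over $k$. For a reciprocal function, $\chi_C(x)$ is defined
at every closed point $x$ of $C^\circ$. We show in this section that it does not
depend on $C$.

\subsection{Totally split sections}
The next lemma supplies curves which meet two given curves in rational points.
Its proof is the usual uniform position argument (cf.\ \cite{BH}).

\begin{lem}\label{lem:split}
Let $C_1,C_2$ be good curves of bounded level, and let $Y\subset\PP^r$ be a bounded
closed subscheme containing neither. Let $v$ be a form whose degree $e$ is bounded
and as in {\rm(B1)}. Assume that at each point of $Y\cap C_i$, the order of
$v|_{C_i}$ is less than the multiplicity of $Y\cap C_i$. Let $V'$ be a dense
bounded open subset of $v+I_Y(e)$. If $q$ is large, there is $y\in V'(k)$ whose
zeros on $C_1\setminus Y$ and $C_2\setminus Y$ are all rational.
\end{lem}
\begin{proof}
We assume $C_1\ne C_2$; otherwise the same proof applies with one curve. Let $V$
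consist of the members of $v+I_Y(e)$ which vanish identically on neither curve.
They all have the same orders at the points of $Y\cap C_i$. Hence the scheme
\[
E_i=\{(y,P)\in V\times(C_i\setminus Y): y(P)=0\}
\]
is finite and flat over $V$, say of degree $n_i$. It is smooth because it is open
in an affine bundle over $C_i\setminus Y$. It is generically \'etale over $V$ by
(B3). Let $G\subset S_{n_1}\times S_{n_2}$ be the geometric monodromy group. The
variety of forms with two distinct marked zeros on $C_i\setminus Y$ is
geometrically irreducible by (B1). So $G$ is doubly transitive on each of the two
sets.

Fix a geometric point $P$ of $C_1\setminus(Y\cup C_2)$ and consider the members
whose restriction to $C_1$ has a multiple zero at $P$. Among them, a triple zero
at $P$ is one further condition. A multiple zero on $C_1$ or $C_2$ at a given
point $P'\notin Y\cup\{P\}$ is two further conditions. Thus some $y$ has a double
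zero at $P$ and otherwise only simple zeros outside $Y$. Over the strict
henselization of $V$ at $y$, the cover $E_2$ splits completely, while $E_1$ is a
disjoint union of sections and one connected regular cover of degree two. Hence
$G$ contains a transposition in $S_{n_1}\times1$, and so it contains
$S_{n_1}\times1$. By symmetry, $G=S_{n_1}\times S_{n_2}$.

The variety of forms with simple zeros, together with an ordering of the zeros on
each $C_i\setminus Y$, is therefore geometrically irreducible. We conclude by (B2).
\end{proof}

\subsection{Congruent curves}
In the following statements, `$N$ is large' means that $N$ exceeds a constant
depending on $c$ and $M$. The lower bound on $q$ may depend on $N$.

\begin{lem}\label{lem:congruent}
Fix $M$, and let $\varphi$ be $N$-reciprocal with $N$ and $q$ large. Let $C$ and
$C'$ be good curves of level at most $M$, defined by tuples of the same degrees
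which are congruent modulo the ideal of $D$. Put $\Sigma=C\cap D=C'\cap D$. Let
$v$ be a form of degree at most $M$ which has no zero on $\Sigma$ and vanishes
identically on neither curve. Then
\[
\chi_C(v\cdot C)=\chi_{C'}(v\cdot C').
\]
Furthermore, $\lambda_C=\lambda_{C'}$.
\end{lem}
\begin{proof}
Choose a general tuple congruent to the given ones. We can pass from either given
tuple to this one by changing one form at a time. By openness, all intermediate
curves are good and $v$ vanishes identically on none of them. So we may assume
$C=C_{(z,s)}$ and $C'=C_{(z',s)}$.

It suffices to prove the formula for $u$ and $uv$, where $u$ is a general form of
a large bounded degree. We may thus suppose that $e=\deg(v)$ is as in (B1) for
$\Sigma$. Lemma~\ref{lem:split} gives $y\in v+I_\Sigma(e)$ such that
$C''=C_{(y,s)}$ is good and both $y\cdot C$ and $y\cdot C'$ consist of rational
points. Since $y/v\equiv1$ modulo $\Sigma$, we have
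\[
\chi_C(v\cdot C)=\varphi(y\cdot C)=\varphi(z\cdot C''),\qquad
\chi_{C'}(v\cdot C')=\varphi(y\cdot C')=\varphi(z'\cdot C'').
\]
The form $z'$ has no zero on $C''\cap D$ because $y$ has none on $\Sigma$. Hence
$z/z'\equiv1$ modulo $C''\cap D$, and $z\cdot C''-z'\cdot C''\in R_N$. This proves
the formula. After enlarging $M$, every unit on $\Sigma$ is a ratio of two forms
like $v$, by (B1). The last assertion follows.
\end{proof}

\begin{prop}\label{prop:extension}
Fix $M$, and let $\varphi$ be $N$-reciprocal with $N$ and $q$ large. Let $x\in U$
be a closed point of degree at most $M$. Then $\chi_C(x)$ is the same for all good
curves $C$ of level at most $M$ through $x$.
\end{prop}
\begin{proof}
We first treat a special case. Let $C=C_{(z,s)}$ and $E=C_{(y,s)}$ be good curves
of bounded level with $\deg(y)\ge N_0$. Suppose that the cycle $y\cdot C=z\cdot E$
is the sum of $x$ and some rational points of $U$. By Lemma~\ref{lem:split} with
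$Y=D$, there is a form $y'$ congruent to $y$ modulo the ideal of $D$ such that
$E'=C_{(y',s)}$ is good and $y'\cdot C$ consists of rational points. Then
\[
\chi_C(y\cdot C)=\chi_C(y'\cdot C)=\varphi(y'\cdot C)
=\chi_{E'}(z\cdot E')=\chi_E(z\cdot E),
\]
where the last equality is Lemma~\ref{lem:congruent}. Subtracting the values at the
rational points gives $\chi_C(x)=\chi_E(x)$.

Now let $C_z$ and $C_{z'}$ be any two good curves of level at most $M$ through
$x$. Let $Y$ be the union of $C_z\cap D$, $C_{z'}\cap D$ and the first
infinitesimal neighbourhood of $x$. Choose a form $v$ of large bounded degree $e$
which has a simple zero at $x$ on both curves and no other zero on $Y$. A general
member of $v+I_Y(e)$ gives good tuples when substituted for $z_1$ and for $z'_1$.
This holds outside $Y$ by \S\ref{sec:bounded}, and at $x$ by the choice of $v$.
By Lemma~\ref{lem:split}, we can choose such a member $y_1$ which cuts out $x$ and
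rational points on both curves. By the special case, neither substitution changes
the value at $x$. We repeat this for the other coordinates. After $d-1$ steps,
both tuples have become $(y_1,\dots,y_{d-1})$.
\end{proof}

We denote the common value by $\Phi(x)$ whenever such a curve exists.

\section{Passage to a finite extension}\label{sec:norm}
Let $(X,D)$ be a pair over $k$. We fix an integer $a\ge2$, on which the bounds in
this section may depend, and let $K/k$ be the extension of degree $a$. Let $\Nm$
denote the push-forward of 0-cycles from $U_K$ to $U$. Every closed point of
degree at most $a$ lies on a good curve of bounded level when $q$ is large. So
for $M$ large, Proposition~\ref{prop:extension} defines a function
\begin{equation}\label{eqn:psi}
\psi\colon U(K)\to\Q/\Z,\qquad\psi(x)=\Phi(\Nm(x)).
\end{equation}
We study $\psi$ on curves over $K$ of level $N_0$. It will be important that this
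level does not depend on $a$.

Call a good tuple of forms of degree $N_0$ over $K$ \emph{separated} if the $a$
conjugates of its curve are in general position. For $d\ge3$, this means that they
are pairwise disjoint. For $d=2$, it means that they are distinct and the
singularities of their union are nodes lying in $U$.

\begin{lem}\label{lem:separated}
The separated tuples have proportion $1-O(q^{-1/2})$ among all tuples of forms of
degree $N_0$ over $K$. The same holds within the class of any separated tuple.
\end{lem}
\begin{proof}
In either case, the Weil restriction of the space of tuples is an affine space
over $k$. Its geometric points are $a$ independently chosen tuples. By (B3), a
general choice gives good curves which are in general position on $U$. They are
disjoint on $D$, by generality in the first case and by hypothesis in the second.
Now apply (B2).
\end{proof}

\begin{prop}\label{prop:norm}
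Let $\varphi$ be $N$-reciprocal, where $N$ and $q$ are large in terms of $c$ and
$a$. Let $\Gamma\subset X_K$ be the curve of a separated tuple. Then $\psi$ agrees
with a character $\chi_\Gamma$ of $\Pic(\Gamma,D)$ at all but a bounded number of
points of $\Gamma^\circ(K)$. The boundary character of $\chi_\Gamma$ depends only
on the subscheme $\Gamma\cap D_K$.
\end{prop}
\begin{proof}
Let $Z\subset X$ be the image of $\Gamma$. Then $\Gamma\to Z$ is the
normalization. It is an isomorphism along $D$, and everywhere if $d\ge3$.

\emph{Step 1: we link $Z$ to a complete intersection.}
Fix a large bounded integer $e$. Choose a good curve $C^0=C_{(w^0,s^0)}$ over $k$,
defined by forms in $I_{Z\cap D}(e)$. This is possible because $Z$ is smooth and
transversal to $D_\red$ at the points of $Z\cap D$. We make this choice depend only
on $Z\cap D$. The scheme $Z\cap D$ is open and closed in $\Sigma=C^0\cap D$.

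By (B1), we can change $(w^0,s^0)$ by elements of $I_D(e)$ to get forms $(w,s)$
vanishing on $Z$. We choose them general with these properties. Then the surface
$S=X\cap\{s=0\}$ is smooth on $U$. For $d=2$ there is nothing to prove. For
$d\ge3$, this follows from (B3) outside $Z$. Along $Z$, the differentials of the
$d-2$ forms lie in the conormal bundle, which has rank $d-1$. Their linear
dependence at a given point has codimension two, so it does not occur on the curve
$Z\cap U$ for a general choice.

Write $Z^+=C_{(w,s)}=Z\cup Z'$. By (B3) on $S\cap U$, the residual curve $Z'$ is
smooth on $U$ and meets $Z$ transversally there, away from the nodes of $Z$. The
curve $Z^+$ is smooth along $D$, and $Z^+\cap D=\Sigma$, because its equations are
congruent to those of $C^0$. Thus $Z^+$ has only nodes, and they lie in $U$.
Finally, choose $w'\in w+I_D(e)$ such that $C'=C_{(w',s)}$ is good.
Lemma~\ref{lem:congruent} gives $\lambda_{C'}=\lambda_{C^0}$.

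\emph{Step 2: we evaluate $\Phi$ on principal divisors.}
Let $f\in K(\Gamma)^\times$ have bounded degree and be a unit above $D$ and above
the nodes of $Z^+$. Let $\tilde f$ be the rational function on $Z^+$ which is $f$
on $Z$ and $1$ on $Z'$. We claim that
\begin{equation}\label{eqn:link}
\Phi(\Nm(\dv(f)))=\lambda_{C^0}(\tilde f|_\Sigma).
\end{equation}

Let $y'$ be a general form of large bounded degree which vanishes on the polar
divisor of $f$ and at the nodes. Then $(y',s)$ is good, $y'$ has no zero on
$\Sigma$, and $y'$ has a simple zero on each branch at each node. The product
$\tilde fy'$ is regular on the normalization of $Z^+$ and vanishes above the
nodes. So it is a regular section on $Z^+$. Let $y$ be a general form lifting it.

The tuple $(y,s)$ is also good. Outside $Z^+$, this follows from
\S\ref{sec:bounded}. The zeros of $y$ on $Z^+$ form a finite subset of $U$. At a
smooth point of $Z^+$, adding a general multiple of $w$ makes $dy\ne0$ on $S$. At
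a node, $y$ has a simple zero on each branch.

On $E=C_{(y,s)}$, we have $w/w'\equiv1$ modulo $E\cap D$. All curves and points in
question have bounded degree, so Proposition~\ref{prop:extension} applies to them
when $M$ is large. It gives
\[
\Phi(y\cdot Z^+)=\chi_E(w\cdot E)=\chi_E(w'\cdot E)=\chi_{C'}(y\cdot C').
\]
The same holds for $y'$. Since $\Nm(\dv(f))=y\cdot Z^+-y'\cdot Z^+$ and
$y/y'=\tilde f$ on $\Sigma$, subtraction proves \eqref{eqn:link}.

\emph{Step 3.}
Let $A\subset\Gamma^\circ(K)$ consist of the points not above the nodes of $Z^+$.
By \eqref{eqn:link} and Lemma~\ref{lem:curve}(3), the restriction of $\psi$ to $A$
defines a character $\chi_\Gamma$ of $\Pic(\Gamma,D)$. By
Lemma~\ref{lem:curve}(2), every unit on $\Gamma\cap D_K$ is the restriction of a
function of bounded degree whose divisor is supported on $A$. Hence
\eqref{eqn:link} identifies the boundary character of $\chi_\Gamma$ with the
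restriction of $\lambda_{C^0}$ to the factor $\sO(Z\cap D)^\times$ of
$\sO(\Sigma)^\times$. This depends only on $\Gamma\cap D_K$.
\end{proof}

\section{Construction of a global character}\label{sec:character}
In this section, $(X,D)$ is a pair over a finite field $K$ with $Q$ elements,
$n\ge2$ is an integer, and $\psi\colon U(K)\to\frac1n\Z/\Z$ is a function.
\emph{All bounds in this section depend on $c$ alone.} We write $x\preceq y$ if
$x\le n^{O(1)}y$.

\subsection{Complexity of sheaves}
Sawin attaches an integer $\cx(\sA)$ to every constructible $\Ql$-complex $\sA$ on
a locally closed subvariety $V$ of a projective space. It depends only on the
geometric isomorphism class of $\sA$. We need the following results from
\cite[\S6]{SFFK}, for bounded varieties and morphisms.
\begin{enumerate}
\item[(C1)] $\sum_i\dim H^i_c(V_{\ov K},\sA)\le\cx(\sA)$, and $\cx(\Ql)=O(1)$.
\item[(C2)] $\cx(\sA\otimes\sB)=O(\cx(\sA)\cx(\sB))$. The functors $f^*$ and $Rf_!$
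multiply the complexity by at most $O(1)$. For a polynomial map of degree
$\delta\ge2$ between affine spaces of bounded dimension, the factor is
$\delta^{O(1)}$.
\item[(C3)] The simple constituents of the perverse cohomology sheaves of $\sA$
have complexity $O(\cx(\sA))$.
\item[(C4)] If $V$ is smooth and irreducible, then the cohomology sheaves of $\sA$
are lisse outside a proper closed subset of degree $O(\cx(\sA))$. This subset has
$O(\cx(\sA)Q^{\dim V-1})$ rational points.
\end{enumerate}
By (C1), the trace formula and Deligne's theorem \cite{Deligne}, a non-constant
character $\beta$ on a smooth geometrically connected variety $V$ satisfies
\begin{equation}\label{eqn:RH}
\Big|\sum_{x\in V(K)}\ee(\beta(x))\Big|\le\cx(\sL_\beta)\,Q^{\dim V-1/2}.
\end{equation}

Call a tuple $z$ of forms of degree $N_0$ \emph{adapted} to $\psi$ if it is good
and $\psi$ agrees with a character $\chi_z\colon\Pic(C_z,D)\to\frac1n\Z/\Z$ at all
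but at most $Q^{1/2}$ points of $C_z^\circ(K)$. The rest of the section proves the
following.

\begin{thm}\label{thm:construct}
There are bounded integers $A$ and $A'$ with the following property. Assume that
$Q\ge n^A$ and that
\begin{enumerate}
\item[(i)] at least three quarters of all tuples of forms of degree $N_0$ are adapted;
\item[(ii)] in the class of some good tuple, at least half of the tuples are
adapted with one and the same boundary character $\lambda$.
\end{enumerate}
Then there are $\alpha\in\Fil_DH^1(U)$ with $\cx(\sL_\alpha)\le n^{A'}$ and a
complex number $\zeta$ of absolute value one such that
\begin{equation}\label{eqn:close}
|\ee(\psi(x)-\alpha(x))-\zeta|\le1/4
\end{equation}
for all but $O(Q^{d-1/2})$ points $x\in U(K)$. These properties determine $\alpha$
up to a constant character.
\end{thm}

\subsection{A complex on $U\times U$}
Let $T$ and $\sC^\circ\to T$ be as in \S\ref{sec:class} for the class in (ii), and
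let $\Sigma$ be the common intersection of its curves with $D$. Let $J\to T$ be
the relative generalized Jacobian with modulus $\Sigma$ (see
\cite[Chapter~V]{Serre} and \cite[Chapters~8, 9]{BLR}). We have
$J_t(K)=\Pic^0(C_t,D)$ for $t\in T(K)$, and there is a difference map
\[
\delta\colon\sC^\circ\times_T\sC^\circ\to J,\qquad(t,x,y)\mapsto x-y.
\]
These objects exist as quasi-projective schemes over the strata of a finite
stratification of the $\Z$-scheme of all pairs and good tuples in question. After
replacing $T$ by a dense bounded open subset, we can therefore assume that $J$,
its group law and $\delta$ are bounded.

Let $L$ be the unipotent $K$-group of units on $\Sigma$ which are $1$ on
$\Sigma_\red$, and put $h=\dim L$. There is a bounded homomorphism
$\iota\colon L_T\to J$ taking $f|_\Sigma$ to $\dv(f)$. Its cokernel is
semi-abelian.

We choose an isogeny $\tau\colon L\to L$ such that $\lambda$ vanishes on
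$\tau(L(K))$. If $p\nmid n$, we take the identity. In general, the Artin--Hasse
exponential identifies $L$ with a product of Weil restrictions of Witt vector
groups $W_s$ over finite extensions $K'/K$ \cite[V.16]{Serre}. Here $[K':K]$ and
$p^{s-1}$ are bounded. On $W_s(K')$, the character $\lambda$ is
$u\mapsto p^{-s}\,{\rm Tr}(p^j\gamma u)$ for a unit $\gamma$ and some $j\ge0$. We
take $\tau(u)=\gamma^{-1}(Fu-u)$ on this factor. If $p\mid n$, this map has degree
$O(p)=O(n)$.

The homomorphism
\[
\pi\colon J\times L\to J,\qquad\pi(j,u)=nj+\iota\tau(u),
\]
is surjective, and its fibres have dimension $h$. Let
$\rho\colon\sC^\circ\times_T\sC^\circ\to U\times U$ be the projection. We set
\[
\sK=R\rho_!\,\delta^*R\pi_!\,\Ql,\qquad m=\dim T+h-2(d-1).
\]
The stalk of $\sK$ at $(x,y)$ is the compactly supported cohomology of the variety
\[
Y_{x,y}=\{(t,j,u): x,y\in C_t,\ \pi(j,u)=x-y\}.
\]
This has dimension at most $m$ if $x\ne y$, and at most $m+d-1$ if $x=y$.

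\begin{lem}\label{lem:cx}
One has $\cx(\sK)\preceq1$.
\end{lem}
\begin{proof}
Using the binary expansion of $n$, we factor multiplication by $n$ on $J$ into the
diagonal $J\to J\times_TJ$, at most $\log_2n$ maps of the form
$(u,v)\mapsto(u,2v)$ or $(u,v)\mapsto(u,u+2v)$, and a projection. Each factor is
bounded, so (C2) gives $\cx(R[n]_!\Ql)\preceq1$. It also gives
$\cx(R\tau_!\Ql)\preceq1$. By the K\"unneth formula, $\sK$ is obtained from these
two complexes by one tensor product and a bounded number of pull-backs and
push-forwards along bounded maps.
\end{proof}

Let $W\subset U\times U$ be the largest open subset, disjoint from the diagonal,
on which the cohomology sheaves of $\sK$ are lisse. Its complement has
$\preceq Q^{2d-1}$ rational points by (C4). Put
$\sG=\mathcal H^{2m}(\sK)(m)|_W$. Its generic stalk is the permutation
representation on the $m$-dimensional components of the geometric generic
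$Y_{x,y}$. Hence $\sG$ has finite monodromy. Its rank is $\preceq1$.

\begin{lem}\label{lem:top}
Over $\ov K$, the sheaf $\sG$ is a direct sum of sheaves
$\sL_\alpha\boxtimes\sL_{-\alpha}$ with $\alpha\in H^1(U_{\ov K},\Q/\Z)$ and
$\cx(\sL_\alpha)\preceq1$.
\end{lem}
\begin{proof}
We work over $\ov K$ and use the notation of Lemma~\ref{lem:closed}. Over
$\ov\eta$, the map $\pi$ is the quotient by the identity component of its kernel,
followed by an \'etale isogeny. So $R^{2h}\pi_!\Ql$ is a direct sum of
multiplicative rank one sheaves on $J_{\ov\eta}$. Their pull-backs under $\delta$
are given by characters $\theta(x)-\theta(y)$ with
$\theta\in H^1(C^\circ_{\ov\eta},\Q/\Z)$.

The geometric generic fibre of $\rho$ is open in an affine space of dimension
$m-h$. The generic stalk of $\sG$ is the top compactly supported cohomology of this
fibre with coefficients in $\delta^*R^{2h}\pi_!\Ql$. It is thus a space of
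coinvariants of the generic stalk of the latter sheaf, and in particular a
quotient of it as a representation of $\Gal(\Omega_2)$. By Lemma~\ref{lem:closed},
it is a sum of characters $\beta\in H^1(F_2,\Q/\Z)$, each of which becomes some
$\theta(x)-\theta(y)$ over $\Omega_2$.

The character $\beta(x,y)+\beta(y,w)-\beta(x,w)$ vanishes over $\Omega_3$. By
Lemma~\ref{lem:closed}, it vanishes over $F_3$. Specializing $w$ to a general
closed point $w_0$, we get
\[
\beta(x,y)=\alpha(x)-\alpha(y),\qquad\alpha=\beta(-,w_0)\in H^1(F_1,\Q/\Z).
\]
The restriction of $\alpha$ to $\Omega_1$ is $\theta$.

We next show that $\alpha$ is unramified along every prime divisor $H\subset U$.
The universal open curve over the whole class is an affine bundle over $U$. The
inverse image of $H$ in it is irreducible. It dominates the class, because by (B1)
some member meets $H$ transversally at a point. Its generic point thus lies on the
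generic open curve, where $\alpha$ is unramified. Since normalization commutes
with smooth base change, $\alpha$ is unramified along $H$. By purity,
$\alpha\in H^1(U_{\ov K},\Q/\Z)$.

As $U\times U$ is smooth, $\sL_\alpha\boxtimes\sL_{-\alpha}[2d]$ is the middle
extension of its restriction to $W$. It is therefore a simple constituent of a
perverse cohomology sheaf of $\sK$. By (C3) and Lemma~\ref{lem:cx}, its complexity
is $\preceq1$. Restricting to $U\times\{y\}$ gives $\cx(\sL_\alpha)\preceq1$.
\end{proof}

\subsection{Correlation with a character}

\begin{lem}\label{lem:correlate}
If $A$ is large, there is $\alpha\in H^1(U,\Q/\Z)$ with
$\cx(\sL_\alpha)\preceq1$ such that
\[
\mu=Q^{-d}\sum_{x\in U(K)}\ee(\psi(x)-\alpha(x))
\]
satisfies $|\mu|\ge n^{-O(1)}$.
\end{lem}
\begin{proof}
We estimate
\[
S=\sum_{x,y\in U(K)}\ee(\psi(y)-\psi(x))\,|Y_{x,y}(K)|
\]
in two ways. For $t\in T(K)$, let $\Theta_t$ be the group of characters of
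$J_t(K)$ which vanish on $\pi(J_t(K)\times L(K))$. Extend each of them to
$\Pic(C_t,D)$. Since $|L(K)|=Q^h$, the number of rational points of $\pi^{-1}(j)$
is $Q^h\sum_{\theta\in\Theta_t}\ee(\theta(j))$. Consequently,
\[
S=Q^h\sum_{t\in T(K)}\sum_{\theta\in\Theta_t}
\Big|\sum_{x\in C_t^\circ(K)}\ee(\theta(x)-\psi(x))\Big|^2.
\]
If $t$ is adapted with boundary character $\lambda$, then $\chi_t$ restricts to an
element of $\Theta_t$ by the choice of $\tau$. Its inner sum has absolute value at
least $Q/2$. By (ii), there are at least $Q^{\dim T}/3$ such $t$. So
$S\ge Q^{m+2d}/12$.

On the other hand, all stalks of $\sK$ have total dimension $\preceq1$ by (C1) and
(C2). We apply the trace formula and Deligne's theorem to $Y_{x,y}$. The pairs
outside $W$, including the diagonal ones, contribute $\preceq Q^{m+2d-1}$ to $S$.
For $(x,y)\in W(K)$, the number $|Y_{x,y}(K)|$ is $Q^m\,{\rm tr}_{\sG}(x,y)$ up to
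an error $\preceq Q^{m-1/2}$. For $A$ large, we get
\[
\Big|\sum_{(x,y)\in W(K)}\ee(\psi(y)-\psi(x))\,{\rm tr}_{\sG}(x,y)\Big|
\ge Q^{2d}/24.
\]

Frobenius permutes the geometric isotypic components of $\sG$, and only the stable
ones contribute to the trace. For a stable component, the geometric character
$\alpha$ of Lemma~\ref{lem:top} is Galois invariant. It extends to $U$ because
$H^2(K,\Q/\Z)=0$. Hence
\[
{\rm tr}_{\sG}(x,y)=\sum_\alpha c_\alpha\,\ee(\alpha(x)-\alpha(y)),\qquad
\sum_\alpha|c_\alpha|\le{\rm rank}(\sG)\preceq1.
\]
For one of these $\alpha$, the sum of $\ee(\psi(y)-\alpha(y)-\psi(x)+\alpha(x))$
over $W(K)$ has absolute value at least $n^{-O(1)}Q^{2d}$. This sum differs from
$Q^{2d}|\mu|^2$ by $\preceq Q^{2d-1}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construct}]
Take $\alpha$ from Lemma~\ref{lem:correlate} and put $g=\ee(\psi-\alpha)$. For a
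uniformly random tuple $z$ of forms of degree $N_0$, let $S(z)$ be the sum of $g$
over $C_z^\circ(K)$. The events $x\in C_z$ are pairwise independent and have
probability $Q^{1-d}$. So $S(z)$ has mean $Q\mu$ and variance at most $2Q$. Thus
\begin{equation}\label{eqn:Cheb}
|S(z)-Q\mu|\le4Q^{1/2}
\end{equation}
for at least $7/8$ of the tuples.

Consider the compactly supported direct image of $\sL_\alpha$ along the universal
open curve over the space of all good tuples. Its complexity is $\preceq1$. By
(C4), at most $1/16$ of all tuples are good but outside its lisse locus, provided
$A$ is large. By (i), we can choose an adapted tuple $z$ in the lisse locus which
satisfies \eqref{eqn:Cheb}. Write $C=C_z$.

By (C1), (C2) and the Grothendieck--Ogg--Shafarevich formula, the conductor of
$\alpha|_C$ has degree $\preceq1$. The same then holds for $\chi_z-\alpha|_C$. The
sum of this character over $C^\circ(K)$ is $Q\mu+O(Q^{1/2})$. For $A$ large, this
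exceeds the Weil bound for a non-constant character. Hence $\chi_z-\alpha|_C$ is
constant. We draw two conclusions.

First, $\alpha|_C$ has conductor at most $C\cap D$. Since $z$ is in the lisse
locus, the Euler characteristic of $\sL_\alpha$ on $C^\circ$ has its generic
value. So does the sum of its Swan conductors. All the inequalities in
Lemma~\ref{lem:conductor} are therefore equalities for $C$. As $C$ meets every
$D_i$, we get $\alpha\in\Fil_DH^1(U)$.

Second, $|\mu|=1+O(Q^{-1/2})$. With $\zeta=\mu/|\mu|$, this gives
\[
\sum_{x\in U(K)}|g(x)-\zeta|^2=2|U(K)|-2Q^d|\mu|=O(Q^{d-1/2}),
\]
which implies \eqref{eqn:close}.

If $\alpha'$ has the same properties, then
$|\sum_x\ee(\alpha(x)-\alpha'(x))|\ge Q^d/4$. By (C2) and \eqref{eqn:RH}, the
character $\alpha-\alpha'$ is constant once $A$ is large in terms of $A'$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
We now choose the constants. Let $\kappa$ be the integer of
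Lemma~\ref{lem:curve}(1) for good curves of level $N_0$, and let $A$ be as in
Theorem~\ref{thm:construct}. Both depend only on $c$. Fix a prime $a\ge\kappa A$.
Next choose $M\ge a+2$ large enough for \S\ref{sec:norm}, then $N\ge M$ large
enough for \S\ref{sec:closed}, and finally $q_0$. Let $(X,D)$ be a pair over a
field $k$ with $q\ge q_0$ elements.

\subsection{Proof of Theorem~\ref{thm:main-3}}
We saw in \S\ref{sec:prelim} that (1) implies (2).

\emph{Uniqueness.}
Suppose that $\chi\in\Fil_DH^1(U)$ vanishes at all rational points. Choose a good
tuple $z^0$ of forms of degree $N_0$ over $k$, and let $T$ be as in
\S\ref{sec:class}. By Lemma~\ref{lem:curve}, $\chi$ is trivial on $C_{z^0}^\circ$.
For each finite extension $k'/k$, the function $x\mapsto\chi_{k'}(x)$ on $U(k')$
is $N$-reciprocal. Lemma~\ref{lem:congruent} over $k'$ shows that its boundary
character vanishes on $C_t$ for every $t\in T(k')$.

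The Swan conductors of $\sL_\chi$ thus vanish on all closed fibres of
$\sC^\circ\to T$, and hence on all fibres. By Deligne's semicontinuity theorem,
the dimension of $H^2_c(C^\circ_{\bar t},\sL_\chi)$ is constant on $T$. It is one
at $z^0$, so $\chi$ is trivial on $C^\circ_{\ov\eta}$. By Lemma~\ref{lem:closed},
$\chi$ is constant. It vanishes at a rational point, so $\chi=0$.

\emph{Existence.}
Let $\varphi$ be $N$-reciprocal. Constant functions come from constant characters,
so we may assume $\varphi(x_0)=0$ for some $x_0\in U(k)$. Any $x\in U(k)$ lies
with $x_0$ on a good curve of level $N_0$. Hence $\varphi(x)$ has order at most
$q^\kappa$. The primary components of $\varphi$ are again $N$-reciprocal, and we
can treat them separately. We may therefore assume that $\varphi$ takes values in
$\frac1n\Z/\Z$, where $n$ is a prime power with $2\le n\le q^\kappa$.

Let $K/k$ have degree $a$, so that $Q=|K|\ge n^A$. The function $\psi$ of
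\eqref{eqn:psi} and the characters $\chi_\Gamma$ of Proposition~\ref{prop:norm}
take values in $\frac1n\Z/\Z$. By that proposition and Lemma~\ref{lem:separated},
$\psi$ satisfies (i) and (ii) of Theorem~\ref{thm:construct}. Let $\alpha$ be the
resulting character on $U_K$.

The function $\psi$ is invariant under $\Gal(K/k)$. The conjugates of $\alpha$
therefore have the same properties as $\alpha$, and they differ from it by
constants. So the class of $\alpha$ in $H^1(U_{\ov k},\Q/\Z)$ is invariant under
$\Gal(\ov k/k)$. It comes from a character $\chi$ on $U$, and
$\chi\in\Fil_DH^1(U)$ because this condition is geometric. After changing $\zeta$,
we may take $\alpha=\chi_K$ in \eqref{eqn:close}.

It remains to show that $\varphi-\chi$ is constant on $U(k)$. Let $x_1\ne x_0$ be a
rational point. Choose at random a tuple of forms of degree $a+2$ over $k$
vanishing at $x_0$ and $x_1$. It is good with probability at least $1/2$. A given
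point of $U(K)\setminus U(k)$ has degree $a$ over $k$, so it lies on the curve with
probability $Q^{1-d}$. The expected number of such points on the curve at which
\eqref{eqn:close} fails is thus $O(Q^{1/2})$.

Since $q\le Q^{1/2}$, there is a good curve $C$ through $x_0$ and $x_1$ such that
\eqref{eqn:close} holds at all but $O(Q^{1/2})$ points of $C^\circ(K)$. On this
set, $\psi-\alpha$ is given by the base change to $K$ of the character
$\chi_C-\chi|_C$, whose conductor is at most $C\cap D$. The sum of this character
over $C^\circ(K)$ has absolute value at least $Q/2$. By the Weil bound,
$\chi_C-\chi|_C$ is constant. Hence
$\varphi(x_1)-\chi(x_1)=\varphi(x_0)-\chi(x_0)$. Adding a constant character to
$\chi$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main-1}}
Put $P=\Z[U(k)]/R_N$. Its degree zero part $P_0$ is generated by the differences
$x-x_0$. These are torsion, since $x$ and $x_0$ lie on a good curve of level
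$N_0$. So $P\cong\Z\oplus P_0$ with $P_0$ finite. Theorem~\ref{thm:main-3} says
that the map
\[
\Fil_DH^1(U)\to{\rm Hom}(P,\Q/\Z)
\]
is defined and bijective. It matches constant characters with constant functions.
By Pontryagin duality, $\pi_1^{\adiv}(X,D)$ is the profinite completion
$\widehat\Z\oplus P_0$ of $P$, compatibly with the degree maps. This proves the
first assertion. The second is Lemma~\ref{lem:curve}(3) for the good curves of
level at most $N$. \qed

\subsection{Proofs of the corollaries}
Let $G$ be $H^d_{\rm nis}(X,\sK^M_{d,(X,D)})$, or $\CH_0(X|D)$ if $X$ is smooth.
By \cite{GK-idele}, together with \cite{Kerz-Saito} and \cite{BKS} in the second
case, there is a degree preserving reciprocity map $G\to\pi_1^{\adiv}(X,D)$. It
takes the class of a closed point to its Frobenius element, and it is an
isomorphism in degree zero. Hence $G$ and $\Z[U(k)]/R_N$ both map isomorphically
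onto the subgroup of elements of integral degree. This proves
Corollary~\ref{cor:main-2}.

In the situation of Corollary~\ref{cor:main-4}, choose a finite field $k$ with at
least $q_0$ elements over which the pair, the points of the cycle and the given
rational equivalence are all defined. The cycle then lies in $R_N$ by
Corollary~\ref{cor:main-2}. The last assertion of Theorem~\ref{thm:main-1} writes
it in the required form. \qed

\end{document}
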